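\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\la}{\left\langle}
\newcommand{\ra}{\right\rangle}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bF}{\overline F}
\newcommand{\pr}[1]{{(#1)}}

\begin{document}

\title[Multi-layer models with orthogonally invariant weights]{Free energy of multi-layer generalized linear models with orthogonally invariant weights}
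\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit of the free energy of a multi-layer generalized linear model of any depth whose weight matrices are orthogonally invariant with arbitrary limiting spectra. The activations need only be measurable, and only second moments are assumed. This proves the replica formula conjectured by Reeves and by Gabri\'e et al., on chains and on trees. To our knowledge, the formula was open even for one linear layer. The proof removes one Haar matrix at a time by solving a Hamilton--Jacobi equation in one spatial variable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and main results}

Fix a depth $L\geq1$, and dimensions $n_l=n_l(n)$ such that $n_0=n$ and $n_l/n\to\alpha_l\in(0,\infty)$. A random signal $X^\pr{0}=X\in\R^n$ is propagated through the layers by
\begin{align}\label{e.model}
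Z^\pr{l}=W^\pr{l}X^\pr{l-1},\qquad X^\pr{l}_j=\varphi_l\left(Z^\pr{l}_j,A^\pr{l}_j\right),\qquad 1\leq j\leq n_l,\quad 1\leq l\leq L.
\end{align}
Here $W^\pr{l}$ is an $n_l\times n_{l-1}$ random matrix, $\varphi_l:\R\times\R^{k_l}\to\R$ is measurable, and the $A^\pr{l}_j$ are hidden noise variables. The signal, the matrices and the noises are independent. The statistician knows $W=(W^\pr{l})_l$ and observes
\begin{align*}
Y^\circ=\sqrt\beta X^\pr{L}+G,
\end{align*}
where $\beta\geq0$ and $G$ is an independent standard Gaussian vector. Writing $P_{X^\pr{L}|W}$ for the conditional law of $X^\pr{L}$ given $W$, we define the free energy by
\begin{align*}
F^\circ_{\beta,L,n}=\frac1n\log\int e^{-\frac12|Y^\circ-\sqrt\beta x|^2}P_{X^\pr{L}|W}(\dd x).
\end{align*}
Its mean is $-\frac{n_L}{2n}-\frac1nI(X^\pr{L};Y^\circ\,|\,W)$, where $I$ denotes mutual information.

Throughout, $\R_+=[0,\infty)$, and $V,N,G_1$ are standard Gaussian variables, independent of each other and of the model~\eqref{e.model}. Our assumptions are the following.
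\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} The entries of $X$ are i.i.d.\ with a fixed law, and $\rho_0=\E X_1^2\in(0,\infty)$. For each $l$, the $A^\pr{l}_j$ are i.i.d.\ with a fixed law.
\item\label{H2} The law of $W^\pr{l}$ is invariant under left and right multiplication by orthogonal matrices. The empirical spectral distribution of $(W^\pr{l})^\intercal W^\pr{l}$ converges weakly in probability to a deterministic law $\mu_l$, and its expected first moment converges to $\int\lambda\,\dd\mu_l(\lambda)\in(0,\infty)$.
\item\label{H3} The numbers defined recursively by
\begin{align*}
\tau_l=\frac{\alpha_{l-1}}{\alpha_l}\rho_{l-1}\int\lambda\,\dd\mu_l(\lambda),\qquad \rho_l=\E\,\varphi_l\left(\sqrt{\tau_l}N,A^\pr{l}_1\right)^2
\end{align*}
satisfy $\rho_l\in(0,\infty)$ and $\frac1{n_l}\E|X^\pr{l}|^2\to\rho_l$.
\end{enumerate}

The limit involves one scalar function for the signal, one for each matrix and one for each activation. For $b\geq0$, set
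\begin{gather*}
\Psi_0(b)=I\left(X_1;\sqrt bX_1+G_1\right),\qquad \Lambda_l(c,b)=\frac12\int\log(1+cb\lambda)\,\dd\mu_l(\lambda),\\
\Psi_l(c,b)=I\left(\chi;\sqrt b\chi+G_1\,\Big|\,V\right),\quad\text{where }\chi=\varphi_l\left(\sqrt{\tau_l-c}\,V+\sqrt cN,A^\pr{l}_1\right),
\end{gather*}
with $c\geq0$ in $\Lambda_l$ and $c\in[0,\tau_l]$ in $\Psi_l$. With the convention $r_{L+1}=\beta$, let
\begin{align}\label{e.phi}
\begin{split}
\phi_L(\beta;r,\hat r,c,\hat c)=\Psi_0(r_1)&+\sum_{l=1}^L\alpha_{l-1}\left(\Lambda_l(c_l,\hat r_l)-\frac12\log(1+r_lc_l)\right)\\
&+\sum_{l=1}^L\alpha_l\left(\Psi_l(\hat c_l,r_{l+1})-\frac12\log(1+\hat r_l\hat c_l)\right).
\end{split}
\end{align}
The variables range over $r_l,\hat r_l\in\R_+$, $c_l\in[0,\rho_{l-1}]$ and $\hat c_l\in[0,\tau_l]$. A point of this domain is \emph{critical} if all partial derivatives in these variables vanish there, with one-sided derivatives on the boundary.

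\begin{theorem}\label{t}
Assume~\ref{H1}--\ref{H3}. For every $\beta\geq0$,
\begin{align*}
\lim_{n\to\infty}F^\circ_{\beta,L,n}=-\frac{\alpha_L}2-\inf_{r,\hat r}\ \sup_{c,\hat c}\ \phi_L(\beta;r,\hat r,c,\hat c)\qquad\text{in }L^1.
\end{align*}
If each $\varphi_l$ is Lipschitz in its first argument, uniformly in the second, then the inf-sup is the smallest critical value of $\phi_L(\beta;\cdot)$.
\end{theorem}

The layers may also branch. Let $\cT$ be a finite tree with root $0$, and let $l^-$ be the parent of a vertex $l\neq0$. The model on $\cT$, the assumptions and the ranges of the variables are obtained by replacing $l-1$ with $l^-$ above. Given $\beta\in\R_+^\cT$, we observe $Y^\pr{l}=\sqrt{\beta_l}X^\pr{l}+G^\pr{l}$ at every vertex, with independent standard Gaussian noises. Put $b_l=\beta_l+\sum_{k:\,k^-=l}r_k$ and
\begin{align}\label{e.phi_tree}
\begin{split}
\phi_\cT(\beta;r,\hat r,c,\hat c)=\Psi_0(b_0)&+\sum_{l\neq0}\alpha_{l^-}\left(\Lambda_l(c_l,\hat r_l)-\frac12\log(1+r_lc_l)\right)\\
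&+\sum_{l\neq0}\alpha_l\left(\Psi_l(\hat c_l,b_l)-\frac12\log(1+\hat r_l\hat c_l)\right).
\end{split}
\end{align}

\begin{theorem}\label{t.tree}
Assume~\ref{H1}--\ref{H3} on $\cT$. For every $\beta\in\R_+^\cT$,
\begin{align}\label{e.tree}
\lim_{n\to\infty}\frac1nI\left((X^\pr{l})_{l\in\cT};(Y^\pr{l})_{l\in\cT}\,\Big|\,W\right)=\inf_{r,\hat r}\ \sup_{c,\hat c}\ \phi_\cT(\beta;r,\hat r,c,\hat c).
\end{align}
Under the Lipschitz condition of Theorem~\ref{t}, this is the smallest critical value of $\phi_\cT(\beta;\cdot)$.
\end{theorem}

The output noise need not be Gaussian. In the next statement, $\mathrm{KL}$ is the relative entropy.

\begin{corollary}\label{c.channel}
Assume~\ref{H1}--\ref{H3} on $\cT$, with no activations at the leaves. Suppose that the only observations are conditionally independent outputs $Y^\pr{l}_j\sim Q_l(\cdot\,|Z^\pr{l}_j)$ at the leaves $l\neq0$, where $Q_l$ is a Markov kernel into a standard Borel space such that
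\begin{align}\label{e.KL}
\mathrm{KL}\big(Q_l(\cdot\,|z)\,\|\,\nu_l\big)\leq C(1+z^2),\qquad\forall z\in\R,
\end{align}
for some probability measure $\nu_l$. Then $\frac1nI(Z;Y|W)$, where $Z$ and $Y$ collect the leaves, converges to the right-hand side of~\eqref{e.tree} at $\beta=0$, with $\Psi_l(c,\cdot)$ replaced at each leaf by the mutual information, given $V$, between the input $\sqrt{\tau_l-c}\,V+\sqrt cN$ of $Q_l$ and its output.
\end{corollary}

Proposition~\ref{p.legendre} rewrites~\eqref{e.tree} as a single infimum, and Corollary~\ref{c.mmse} identifies its minimizer with the minimal mean square errors.

Each bracket in~\eqref{e.phi} comes from one of the two Haar matrices in the singular value decomposition of $W^\pr{l}$. The main step of the proof is Proposition~\ref{p.step}. It expresses the information obtained by rotating a vector and passing its coordinates through a channel in terms of the information obtained by observing the same vector in Gaussian noise. Theorem~\ref{t} follows from $2L$ applications of this step.

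\subsection{Comments on assumptions}

The positivity conditions rule out layers that carry no signal. The convergence in~\ref{H3} is automatic when $\E\varphi_l(z,A^\pr{l}_1)^2\leq C(1+z^2)$, by Lemma~\ref{l.tame}. Hence the ReLU, the sign function, quantizers and dropout are all allowed. Condition~\eqref{e.KL} holds for every channel with finitely many outputs, including noiseless ones, and for any measurable function of $z+N$.

Assumption~\ref{H2} allows unbounded spectra, outliers and atoms at zero, and does not restrict the signal-to-noise ratio. It covers Haar matrices and their truncations, as well as matrices with i.i.d.\ centered Gaussian entries of variance $1/n_{l-1}$, which are the weights of~\cite{CX}. For the linear model, where $L=1$ and $\varphi_1(z,a)=z$, right invariance is enough, because a known rotation of $Y^\circ$ does not change the free energy.

We use the invariance in an essential way, and we do not address universality beyond invariant ensembles. We also give no rate of convergence.

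\subsection{Related works}

For Gaussian weights, the limit was proved for the linear model in~\cite{RP,BDMK}, for one nonlinear layer in~\cite{BKMMZ}, and for two layers in~\cite{Gab}. Chen and Xia~\cite{CX} treated any depth, for bounded signals and bounded activations $\varphi_l$ with $2^l$ bounded derivatives, and obtained a formula with $2L$ alternating optimizations. Theorem~\ref{t} extends their result in the weights, the activations and the signal.

For invariant weights, the replica prediction goes back to~\cite{TUK,TCVS} for the linear model and to~\cite{Kab} for one nonlinear layer. Gabri\'e et al.~\cite[Claim~1]{Gab} conjectured that the multi-layer limit is the smallest critical value of a potential. At critical points, their variables are related to ours by
\begin{align*}
\tilde A_l=r_l,\qquad V_l=\frac{c_l}{1+r_lc_l},\qquad A_l=\frac{\hat r_l}{1+\hat r_l\hat c_l},\qquad\tilde V_l=\hat c_l.
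\end{align*}
Reeves~\cite{Ree} postulated the formula on trees, in the form given in Proposition~\ref{p.legendre}, and proved it for linear Gaussian networks. For non-Gaussian signals, the linear model was solved for products with an i.i.d.\ Gaussian factor in~\cite{BMMK}, and for sufficiently narrow spectra in~\cite{LFSW}. The recent paper~\cite{ZJVM} records the general one-layer and multi-layer formulas as conjectures. Spin glasses and spherical perceptrons with invariant disorder and no planted signal were solved in~\cite{OAI1,OAI2}. The proof in~\cite{OAI1} also uses a comparison function and Gaussian projections inside eigenspaces, but we do not rely on these results.

Several of our tools come from earlier work. The induction on layers follows~\cite{CX}. Proving concentration only at contact points with a test function is the idea behind the viscosity approach of~\cite{Mou,CMX}. The use of conditional central limit theorems to compute the information in one measurement appears in~\cite{RP,Ree}. The monotonicity in Lemma~\ref{l.R} is a form of the single-crossing property of~\cite{GWSV}, and Lemma~\ref{l.stab} is a pathwise version of the continuity of entropy in~\cite{PW}. The new ingredient is an interpolation that trades the channel for a Gaussian one, coordinate by coordinate. The Gaussian coordinates keep a full rotational symmetry. This symmetry determines the law of the cavity field, and it takes the place of Gaussian integration by parts on the weights.

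Section~\ref{s.approx} introduces the interpolation and derives the Hamilton--Jacobi equation. Section~\ref{s.solve} solves it. Section~\ref{s.cvg} iterates the result and proves the statements above. The approximation and concentration estimates are gathered in Section~\ref{s.aux}.

\section{Approximate Hamilton--Jacobi equations}\label{s.approx}

This section deals with a single Haar matrix. Its result is Proposition~\ref{p.hj}, which gives an equation for an enriched free energy wherever the latter is touched from below by a parabola.

\subsection{Enrichment}

We split the randomness into a hidden standard Gaussian vector $\xi$ and an independent \emph{disorder} $\omega$, which the statistician knows. The disorder has independent components: a standard Gaussian vector $\eta$, a fixed number of Haar orthogonal matrices $O_j$ with dimensions proportional to $n$, and possibly other variables, such as singular values. Every law on $\R^k$ is a measurable image of a Gaussian law, so our models are of this type. We call a variable \emph{fresh} if it is a new independent component of $\xi$ or $\omega$.

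Let $T=T(\xi,\omega)$ be a square integrable vector, and let $G$ be an independent standard Gaussian vector of the same dimension. Set
\begin{align}\label{e.density}
\begin{split}
\imath_n(T)&=-\frac1n\log\int e^{-G\cdot(T-x)-\frac12|T-x|^2}P_{T|\omega}(\dd x),\\
\cI_n(T)&=\E\,\imath_n(T)=\frac1nI(T;T+G\,|\,\omega).
\end{split}
\end{align}
We write $(T,T')$ for the concatenation of two vectors. Let $O'_j$ be $O_j$ with its first row multiplied by $\det O_j$, and put $\Theta=(\xi,\eta,(\sqrt nO'_j)_j)$.

\begin{definition}
A sequence of vectors $T$ of dimension $O(n)$ is \emph{regular} if $T=h_n(\Theta)$, where $|h_n|\leq C\sqrt n$ and $h_n$ is $C$-Lipschitz for the Euclidean norms, with $C$ independent of $n$. It is \emph{tame} if, for every $\eps>0$, there is a regular $T'$ with $\limsup_n\frac1n\E|T-T'|^2\leq\eps$.
\end{definition}

Concatenations and scalar multiples of tame sequences are tame. We show in Section~\ref{s.aux} that $\imath_n$ is continuous in $T$, that it concentrates when $T$ is tame, and that each step of~\eqref{e.model} preserves tameness.

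In this section and the next, $X$ denotes a generic vector, which will later be one of the layers. Let $O$ be a fresh Haar matrix and $Z=OX$. Let $A_i$ and $B_i$ be fresh standard Gaussian vectors of fixed dimensions, with $A_i$ hidden and $B_i$ known. Given $\rho>0$ and a measurable real function $\psi$ with $\|\psi\|_\rho^2=\E\psi(\sqrt\rho N,A_1,B_1)^2<\infty$, define, for $c\in[0,\rho]$ and $r>-1/\rho$,
\begin{gather}
\Psi(c)=I(\chi;\chi+G_1\,|\,V,B_1),\quad\text{where }\chi=\psi\left(\sqrt{\rho-c}\,V+\sqrt cN,A_1,B_1\right),\label{e.Psi}\\
\sH(r,c)=\Psi(c)-\frac12\log(1+rc).\notag
\end{gather}

For the rest of this section, we assume that
\begin{align}\label{e.standing}
(T,X)\text{ is tame},\qquad X\in\R^n,\qquad|X|^2=n\rho,\qquad\psi\text{ is bounded and Lipschitz}.
\end{align}
For $t\in[0,1]$, let $\sigma_1,\dots,\sigma_n$ be i.i.d.\ Bernoulli variables of mean $t$, obtained by thresholding fresh coordinates of $\eta$. For $r\geq0$, set
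\begin{gather*}
S_i=\sigma_i\psi(Z_i,A_i,B_i)+(1-\sigma_i)\sqrt rZ_i,\\
F_n(t,r)=\imath_n(T,S),\qquad\bF_n(t,r)=\cI_n(T,S).
\end{gather*}
The sign of $F_n$ is opposite to that of $F^\circ_{\beta,L,n}$, so that $\bF_n$ is a mutual information. At the endpoints,
\begin{align}\label{e.ends}
\bF_n(0,r)=\cI_n(T,\sqrt rX),\qquad\bF_n(1,r)=\cI_n\big(T,\psi(OX,A,B)\big),
\end{align}
where $\psi$ acts on each coordinate.

\begin{proposition}\label{p.hj}
Assume~\eqref{e.standing} and fix $t\in(0,1)$ and $C>0$. Suppose that, along a subsequence, $r_n\to r\in(0,\infty)$, $p_n\to p$, and
\begin{align}\label{e.contact}
\bF_n(t,r')\geq\bF_n(t,r_n)+p_n(r'-r_n)-C(r'-r_n)^2,\qquad\forall r'\geq0.
\end{align}
Then there is $c\in[0,\rho]$ such that, along this subsequence,
\begin{align*}
p=\frac{1-t}2\,\frac c{1+rc}\qquad\text{and}\qquad\partial_t\bF_n(t,r_n)\to\sH(r,c).
\end{align*}
\end{proposition}

Since $p_n=\partial_r\bF_n(t,r_n)$, the limiting equation is
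\begin{align}\label{e.HJ}
\partial_tF=\sH\left(r,\frac{2\partial_rF}{1-t-2r\partial_rF}\right).
\end{align}

\subsection{Proof of Proposition~\ref{p.hj}}

\subsubsection{Preliminaries}

We write $Y=S+G$ for the observation of $S$. Let $\la\cdot\ra$ be the conditional law of $\xi$ given the disorder and the observations of $T$ and $S$. Independent samples from it give replicas $z,z^1,z^2,\dots$ of $Z$. The Nishimori identity states that the joint law under $\E\la\cdot\ra$ of the disorder, the observations and the replicas is unchanged when one replica is replaced by $Z$.

Let $U=\{i:\sigma_i=0\}$, and write $x_U$ for the restriction of a vector $x$ to $U$. The vector $Z$ is uniform on the sphere of radius $\sqrt{n\rho}$ and is independent of $\sigma$. Hence $\E Z_1^4\leq3\rho^2$, the law of $Z_1$ tends to $\mathcal N(0,\rho)$, and
\begin{align}\label{e.norm}
\frac{|U|}n\to1-t,\qquad\frac{|Z_U|^2}n\to(1-t)\rho\qquad\text{in probability}.
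\end{align}

\subsubsection{Derivatives in $r$}

The only part of the exponent in~\eqref{e.density} that depends on $r$ is $-H_r$, where, with $D=(Z-z)_U$,
\begin{align*}
H_r=\sqrt r\,G_U\cdot D+\frac r2|D|^2=\frac12\left|(Y-\sqrt rz)_U\right|^2-\frac12|G_U|^2.
\end{align*}
Given $\sigma$, both squared norms on the right are chi-square variables with $|U|$ degrees of freedom, by the Nishimori identity. Therefore, for $r>0$,
\begin{align}\label{e.L}
\cL:=\partial_rH_r=\frac{H_r}{2r}+\frac14|D|^2,\qquad\E\la H_r\ra=0,\qquad\E\la H_r^2\ra\leq2n.
\end{align}
Differentiating $F_n$ and using $|D|\leq2\sqrt{n\rho}$, we get
\begin{align}\label{e.dr}
\partial_rF_n=\frac{\la\cL\ra}n,\qquad\partial_r^2F_n=\frac{\la\partial_r\cL\ra-\la(\cL-\la\cL\ra)^2\ra}n,\qquad|\partial_r\cL|\leq\frac{\sqrt{n\rho}\,|G|}{2r^{3/2}}.
\end{align}
The Nishimori identity also gives $\E\la|D|^2\ra=2\E|Z_U|^2-2\E|\la z_U\ra|^2$. Thus
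\begin{align}\label{e.lip}
0\leq\partial_r\bF_n\leq\frac{(1-t)\rho}2,\qquad\forall t\in[0,1],\ r>0.
\end{align}
By Lemma~\ref{l.stab}, $\bF_n$ is continuous at $r=0$.

\subsubsection{Derivative in $t$}

Let $\pi_n$ be the conditional law of $Z_1$ given all the disorder and observations, except $Y_1$, $B_1$ and the variable defining $\sigma_1$. We call it the cavity law. Note that $(\sigma_1,A_1,B_1,G_1)$ is independent of $Z_1$ and of this conditioning. For a law $\pi$ with finite second moment and an independent variable $x\sim\pi$, set
\begin{align*}
\mathsf D(r,\pi)=I\big(\psi(x,A_1,B_1);\psi(x,A_1,B_1)+G_1\,\big|\,B_1\big)-I\big(x;\sqrt rx+G_1\big).
\end{align*}
The function $\bF_n$ is a polynomial in $t$. As the rows of $O$ are exchangeable, $\partial_t\bF_n$ is the difference between the unnormalized mutual informations given $\sigma_1=1$ and given $\sigma_1=0$. By the chain rule, the observations other than $Y_1$ contribute equally to both. Hence
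\begin{align}\label{e.dt}
\partial_t\bF_n=\E\,\mathsf D(r,\pi_n),\qquad|\mathsf D(r,\pi)|\leq\frac12\|\psi\|_\infty^2+\frac r2\int x^2\,\pi(\dd x).
\end{align}
By Lemma~\ref{l.stab} in dimension one, $\mathsf D$ is jointly continuous when laws are given the quadratic Wasserstein distance.

\subsubsection{Concentration of overlaps}

From now on, we work at $(t,r_n)$ along the given subsequence, and omit $t$. By~\eqref{e.contact}, $\partial_r^2\bF_n(r_n)\geq-2C$. So~\eqref{e.dr} yields
\begin{align}\label{e.thermal}
\E\la(\cL-\la\cL\ra)^2\ra=O(n).
\end{align}
It also yields $\partial_r^2F_n\leq C'|G|/\sqrt n$ on $[r/4,\infty)$. For $\delta\in(0,r/2)$ and large $n$, it follows that
\begin{align*}
\frac{F_n(r_n+\delta)-F_n(r_n)}\delta-\frac{C'\delta|G|}{\sqrt n}\leq\frac{\la\cL\ra}n\leq\frac{F_n(r_n)-F_n(r_n-\delta)}\delta+\frac{C'\delta|G|}{\sqrt n}.
\end{align*}
For fixed parameters, $(T,S)$ is tame by Lemma~\ref{l.tame}. By Lemmas~\ref{l.stab} and~\ref{l.concent}, $F_n-\bF_n$ therefore tends to zero in $L^1$ at $r_n$ and at $r_n\pm\delta$. Once $F_n$ is replaced by $\bF_n$, the quotient on the left is at least $p_n-C\delta$ and the one on the right is at most $p_n+C\delta$, by~\eqref{e.contact}. Since $\delta$ is arbitrary, $\la\cL\ra/n\to p$ in $L^1$.

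Together with~\eqref{e.L} and~\eqref{e.thermal}, this shows that $|D|^2/n\to4p$ in probability under $\E\la\cdot\ra$. Put $v=2p/(1-t)$, which lies in $[0,\rho]$ by~\eqref{e.lip}. From~\eqref{e.norm} and the Nishimori identity, we obtain
\begin{align}\label{e.overlap}
\frac{z^a_U\cdot z^b_U}{|U|}\to\rho-v\mathbf 1_{a\neq b}\qquad\text{in probability, for all }a,b\geq1.
\end{align}

\subsubsection{Identification of the cavity law}

We condition on $\sigma_1=0$. This event has probability $1-t>0$, so~\eqref{e.overlap} still holds, and the law of $\pi_n$ is unchanged. By Bayes' rule, the law of $z_1$ under $\la\cdot\ra$ is now
\begin{align}\label{e.tilt}
\hat\pi_n(\dd x)\propto e^{-\frac12(Y_1-\sqrt{r_n}x)^2}\pi_n(\dd x).
\end{align}

Fix $\sigma$ and an orthogonal matrix $Q$ that acts only on the coordinates in $U$. Replacing $(O,G)$ by $(QO,QG)$ preserves the law of the model. It also preserves the posterior law of $\xi$, because the rows in $U$ enter the likelihood only through $|(Y-\sqrt{r_n}z)_U|$. On the other hand, it replaces each $z^a$ by $Qz^a$. So the law of $(z^1_U,\dots,z^k_U)$ under $\E\la\cdot\ra$, given $\sigma$, is invariant under simultaneous rotations. Consequently, $(z^a_1)_{a\leq k}$ has the law of $(g\cdot z^a_U/|g|)_{a\leq k}$, where $g$ is an independent standard Gaussian vector in $\R^U$. By~\eqref{e.overlap},
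\begin{align}\label{e.clt}
\E\,\hat\pi_n^{\otimes k}\to\E\,\mathcal N\left(\sqrt{\rho-v}\,V,v\right)^{\otimes k}\qquad\text{weakly, for every }k.
\end{align}

Since $\E\int x^4\pi_n(\dd x)\leq3\rho^2$, the random laws $\pi_n$ are tight for the quadratic Wasserstein distance. Let $(\pi,y)$ be a subsequential limit in law of $(\pi_n,Y_1)$. The weight in~\eqref{e.tilt} is bounded, continuous and positive, so $\hat\pi_n$ converges jointly to the law $\hat\pi(\dd x)\propto e^{-\frac12(y-\sqrt rx)^2}\pi(\dd x)$. The law of a random probability measure is determined by its expected tensor powers. Hence~\eqref{e.clt} shows that $\hat\pi$ is a.s.\ Gaussian with variance $v$, a point mass if $v=0$.

We now undo the weight. The measure $\pi(\dd x)\propto e^{\frac12(y-\sqrt rx)^2}\hat\pi(\dd x)$ is finite. This forces $rv<1$ and
\begin{align*}
\pi=\mathcal N(\mathfrak m,c),\qquad c=\frac v{1-rv},
\end{align*}
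for some random $\mathfrak m$. Moreover, $\E\pi=\mathcal N(0,\rho)$. Comparing characteristic functions, we find that $c\leq\rho$ and $\mathfrak m\sim\mathcal N(0,\rho-c)$. Thus the limit of $\pi_n$ in law is unique, and $\E\,\mathsf D(r,\pi)=\sH(r,c)$ by~\eqref{e.Psi}. The variables $\mathsf D(r_n,\pi_n)$ are bounded in $L^2$ by~\eqref{e.dt}, so $\partial_t\bF_n(t,r_n)\to\sH(r,c)$. Since $v=c/(1+rc)$, the proof is complete.\qed

\section{Solution of the equation}\label{s.solve}

We now express the value of $\bF_n$ at $t=1$ through its values at $t=0$. No uniqueness theory for~\eqref{e.HJ} is needed. It suffices to test $\bF_n$ against a smoothed version of
\begin{align*}
K(r)=\max_{c\in[0,\rho]}\sH(r,c),\qquad r>-1/\rho.
\end{align*}
This works because $\sH(r,\cdot)$ first increases and then decreases, as the next lemma shows.

\begin{lemma}\label{l.R}
Suppose that $\|\psi\|_\rho<\infty$.
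\begin{enumerate}
\item\label{i.cont} The function $\Psi$ is continuous on $[0,\rho]$. Replacing $\psi$ by $\tilde\psi$ changes $\Psi$ and $K$ by at most $2\|\psi-\tilde\psi\|_\rho$.
\item\label{i.R} There is a continuous nonincreasing function $R:(0,\rho]\to\R_+$ such that
\begin{align}\label{e.R}
\Psi'(c)=\frac{R(c)}{2(1+cR(c))}.
\end{align}
In particular, $\partial_c\sH(r,c)$ has the sign of $R(c)-r$. We set $R(0)=\lim_{c\to0}R(c)$.
\item\label{i.R0} If $\E(\psi(x,A_1,B_1)-\psi(x',A_1,B_1))^2\leq\kappa(x-x')^2$ for all $x,x'$, then $R(0)\leq\kappa$ and~\eqref{e.R} also holds at $c=0$.
\item\label{i.K} The function $K$ is convex. It equals $\sH(r,\rho)$ for $r\leq R(\rho)$, and $\Psi(0)$ for $r\geq R(0)$. Its subdifferential is
\begin{align}\label{e.dK}
\partial K(r)=\left\{-\frac c{2(1+rc)}:\ c\in[0,\rho],\ \sH(r,c)=K(r)\right\}.
\end{align}
\end{enumerate}
\end{lemma}

\begin{proposition}\label{p.step}
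Let $(T,X)$ be tame, with $X\in\R^m$, $m/n\to\alpha>0$ and $\frac1m\E|X|^2\to\rho>0$. Let $X'=\psi(OX,A,B)$ with $O,A,B$ fresh, and assume that $\frac1m\E|X'|^2\to\|\psi\|_\rho^2<\infty$. If $\cI_n(T,\sqrt rX)\to f(r)$ for every $r\geq0$, then
\begin{align}\label{e.step}
\lim_{n\to\infty}\cI_n(T,X')=\inf_{r\geq0}\{f(r)+\alpha K(r)\}.
\end{align}
\end{proposition}

\subsection{Proof of Lemma~\ref{l.R}}

Lemma~\ref{l.stab} in dimension one gives the bound in~\eqref{i.cont}, and also the continuity of $\Psi$ when $\psi$ is Lipschitz. The general case follows because bounded Lipschitz functions are dense for $\|\cdot\|_\rho$.

For~\eqref{i.R}, let $x=\sqrt{\rho-c}\,V+\sqrt cN$ and $y=\chi+G_1$, with $\chi$ as in~\eqref{e.Psi}. The law of $(x,\chi,y,B_1)$ does not depend on $c$. Observing $V$ is equivalent to observing $y_s=\sqrt sx+G'$, where $G'$ is an independent standard Gaussian variable and $s=1/c-1/\rho$. By the chain rule,
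\begin{align}\label{e.Xi}
\Xi(s):=I(x,\chi;y_s,y\,|\,B_1)=\frac12\log(1+\rho s)+\Psi(c).
\end{align}
Let $M(s)=\E\var(x\,|\,y_s,y,B_1)$. This is a continuous function on $\R_+$, and $0<M(s)\leq c$. We use the standard identities for Gaussian channels~\cite{GSV,GWSV},
\begin{align*}
\Xi'(s)=\frac12M(s),\qquad M'(s)=-\E\left[\var(x\,|\,y_s,y,B_1)^2\right].
\end{align*}
Put $R=1/M-1/c\geq0$. By Jensen's inequality, $M'\leq-M^2$, so $R$ is nondecreasing in $s$ and thus nonincreasing in $c$. Differentiating~\eqref{e.Xi} gives $\Psi'(c)=(c-M)/(2c^2)$, which is~\eqref{e.R}.

For~\eqref{i.R0}, note that $\Psi(c)-\Psi(0)=I(x;y\,|\,V,B_1)$. This is at most the mean relative entropy between the laws of $y$, given $B_1$, for the inputs $x$ and $\sqrt{\rho-c}\,V$. By convexity of the relative entropy, we may also condition on $A_1$, which gives the bound $\kappa c/2$. Since $\Psi'(c)\to R(0)/2$ as $c\to0$, the claim follows.

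Finally, $K$ is a maximum, over a compact set, of smooth convex functions of $r$. So $\partial K(r)$ is the convex hull of the set in~\eqref{e.dK}. By~\eqref{i.R}, the maximizers form an interval, and hence this set is already convex. The two formulas for $K$ follow from the sign of $\partial_c\sH$.\qed

\subsection{Proof of Proposition~\ref{p.step}}

\subsubsection{Reduction}

By Lemmas~\ref{l.R}, \ref{l.stab} and~\ref{l.tame}, replacing $\psi$ by a bounded Lipschitz function $\tilde\psi$ changes both sides of~\eqref{e.step} by $O(\|\psi-\tilde\psi\|_\rho)$ in the limit. So we may take $\psi$ bounded and Lipschitz. By Lemma~\ref{l.concent}, $|X|/\sqrt m\to\sqrt\rho$ in $L^2$. Moving $X$ to a nearest point of the sphere of radius $\sqrt{m\rho}$ therefore preserves tameness and, by Lemma~\ref{l.stab}, all the limits. Lastly, we normalize by $m$ instead of $n$, and then write $n$ for $m$. We are now in the setting of~\eqref{e.standing}, with $\alpha=1$ and $R(0)<\infty$.

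\subsubsection{The test function}

Let $r_+=R(0)+1$, and let $\zeta$ be a smooth probability density supported in $(0,1)$. For $0<\eps<\min\{1,\frac1{2\rho}\}$, set
\begin{align*}
K_\eps(r)=\int K(r-\eps y)\zeta(y)\,\dd y,\qquad r\geq0.
\end{align*}
This function is smooth, and it is constant on $[r_+,\infty)$. For $r<0$ we have $K(r)=\sH(r,\rho)$, so $K'(r)<-\rho/2$. Hence there is $r_->0$ such that $K'_\eps<-\rho/2$ on $[0,r_-]$.

We claim that there are numbers $\delta_\eps\to0$ such that $|K_\eps-K|\leq\delta_\eps$ on $\R_+$ and, for all $r\in[0,r_+]$ and $c\in[0,\rho]$,
\begin{align}\label{e.test}
K'_\eps(r)=-\frac c{2(1+rc)}\quad\Longrightarrow\quad|\sH(r,c)-K_\eps(r)|\leq\delta_\eps.
\end{align}
Indeed, by convexity, $K'_\eps(r)\in\partial K(r')$ for some $r'\in[r-\eps,r]$. By~\eqref{e.dK}, the premise then reads $\frac c{1+rc}=\frac{c'}{1+r'c'}$ for some $c'$ with $\sH(r',c')=K(r')$. This gives $|c-c'|=cc'|r-r'|\leq\rho^2\eps$. The claim follows from the uniform continuity of $\sH$ on $[-\frac1{2\rho},r_+]\times[0,\rho]$.

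\subsubsection{Conclusion}

Define
\begin{align*}
w_n(t)=\min_{r\geq0}\left\{\bF_n(t,r)+(1-t)K_\eps(r)\right\},\qquad t\in[0,1].
\end{align*}
By~\eqref{e.lip} and the choice of $r_\pm$, the minimum is attained at some $r_n(t)\in[r_-,r_+]$. By~\eqref{e.dt}, the functions $w_n$ are Lipschitz uniformly in $n$. So for almost every $t\in(0,1)$ they are all differentiable at $t$, and then
\begin{align*}
w_n'(t)=\partial_t\bF_n(t,r_n(t))-K_\eps(r_n(t)).
\end{align*}
Fix such a $t$, and take any subsequence along which $r_n(t)$ has a limit $r$. Since $K_\eps''$ is bounded, minimality gives~\eqref{e.contact} with $p_n=-(1-t)K'_\eps(r_n(t))$. Proposition~\ref{p.hj} provides a $c$ that satisfies the premise of~\eqref{e.test} and such that $w_n'(t)\to\sH(r,c)-K_\eps(r)$. Therefore $\limsup_n|w'_n(t)|\leq\delta_\eps$. By Fatou's lemma,
\begin{align*}
\limsup_{n\to\infty}|w_n(1)-w_n(0)|\leq\delta_\eps.
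\end{align*}
By~\eqref{e.ends}, $w_n(1)=\cI_n(T,X')$. By~\eqref{e.ends} and~\eqref{e.lip}, $\bF_n(0,\cdot)\to f$ uniformly on $[0,r_+]$, so $w_n(0)\to\inf_{r\geq0}\{f(r)+K_\eps(r)\}$. Letting $\eps\to0$ proves~\eqref{e.step}.\qed

\section{Convergence of the free energy}\label{s.cvg}

We first obtain the inf-sup formulas by iterating Proposition~\ref{p.step}. The same recursion then gives the other forms of the limit. Corollary~\ref{c.channel} is proved last.

\subsection{Iteration}

By~\ref{H2}, we may write $W^\pr{l}=\hat O^\pr{l}\Sigma^\pr{l}O^\pr{l}$ with independent factors, where $\hat O^\pr{l}$ and $O^\pr{l}$ are Haar matrices and $\Sigma^\pr{l}$ is rectangular diagonal with nonincreasing nonnegative entries. Revealing the factors instead of their product does not change the conditional law of the layers. Between $l^-$ and $l$ we insert a vertex that carries
\begin{align*}
\hat X^\pr{l}=\Sigma^\pr{l}O^\pr{l}X^\pr{l^-},\qquad\text{so that}\qquad X^\pr{l}=\varphi_l\left(\hat O^\pr{l}\hat X^\pr{l},A^\pr{l}\right).
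\end{align*}
The signal is tame, because its entries are a fixed square integrable function of independent Gaussian variables. By Lemmas~\ref{l.tame} and~\ref{l.linear} and induction, all these vectors are tame, and $\frac1{n_l}\E|\hat X^\pr{l}|^2\to\tau_l$.

We grow the subdivided tree from the root, one leaf at a time, and allow a Gaussian observation at each of its vertices. Let $f(\beta)$ be the limit of the normalized mutual information for the current tree. For the root alone, $f=\Psi_0$. Suppose that $f(\beta)$ exists for every $\beta$. Attach to a vertex $p$ a new leaf, observed with signal-to-noise ratio $b$. There are two kinds of steps:
\begin{align*}
\begin{array}{c|cccc}
\text{new vector}&\alpha&\rho&\psi&\Psi(c)\\\hline
\hat X^\pr{l}\rule{0pt}{13pt}&\alpha_{l^-}&\rho_{l^-}&\sqrt{b\lambda}\,x,\text{ with }\lambda\sim\mu_l\text{ known}&\Lambda_l(c,b)\\
X^\pr{l}&\alpha_l&\tau_l&\sqrt b\,\varphi_l(x,A^\pr{l}_1)&\Psi_l(c,b)
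\end{array}
\end{align*}
In the first row, Lemma~\ref{l.linear} lets us replace the squared singular values by i.i.d.\ samples from $\mu_l$. We show the dependence on $b$ by writing $\Psi(c,b)$, $\Xi(s,b)$, $\sH(r,c,b)$ and $K(r,b)$.

Apply Proposition~\ref{p.step}, taking for $T$ all the signals observed so far and for $X$ the vector at $p$. Independent Gaussian observations of one vector are equivalent to a single one with the sum of the signal-to-noise ratios. So the limit $f^+$ for the larger tree exists, and
\begin{align}\label{e.rec}
f^+(\beta,b)=\inf_{r\geq0}\{f(\beta+re_p)+\alpha K(r,b)\},
\end{align}
where $e_p$ is the basis vector at $p$. Accordingly, starting from $\phi=\Psi_0$, we define
\begin{align}\label{e.rec_phi}
\phi^+(\beta,b;\theta,r,c)=\phi(\beta+re_p;\theta)+\alpha\sH(r,c,b),
\end{align}
where $\theta$ collects the earlier variables. The new variable $c$ occurs only in the last term. By induction, $f$ is thus the infimum over the $r$-variables of the supremum of $\phi$ over the $c$-variables. For the whole tree, with no observations at the inserted vertices, $\phi$ is~\eqref{e.phi_tree}. This proves~\eqref{e.tree}.

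For a chain, $F^\circ_{\beta,L,n}=-\imath_n(\sqrt\beta X^\pr{L})-\frac1{2n}|G|^2$. Lemma~\ref{l.concent} then gives the convergence in Theorem~\ref{t}.

\subsection{Critical points}

We need three properties of a single step. First, the derivative of $\cI_n(T,\sqrt rX)$ in $r$ is $\frac1{2n}$ times the minimal mean square error for $X$~\cite{GSV}. Comparing with the best scalar multiple of the observation of $\sqrt rX$, we see that $f(\beta+re_p)-\frac\alpha2\log(1+\rho r)$ is nonincreasing in $r$. By Lemma~\ref{l.R}\,\eqref{i.K},
\begin{align}\label{e.restrict}
\text{the infimum in~\eqref{e.rec} may be restricted to }r\geq R(\rho).
\end{align}

Second, $\Xi(s,b)$ is the mutual information of two parallel Gaussian channels with signal-to-noise ratios $s$ and $b$. It is therefore concave and continuously differentiable on $\R_+^2$~\cite{GSV,PP}.

Third, set $g_\rho(u)=\frac12(\log\frac\rho u+\frac u\rho-1)$. For $u\in(0,\rho]$, we claim that
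\begin{align}\label{e.dual}
\Gamma(u,b):=\inf_{r\geq0}\left\{\frac{ru}2+K(r,b)\right\}=\sup_{s\geq0}\left\{\Xi(s,b)-\frac{su}2\right\}-g_\rho(u).
\end{align}
By~\eqref{e.Xi}, $\sH(r,c,b)=\Xi(s,b)-\frac12\log(1+\rho(r+s))$ when $1/c=1/\rho+s$. Also, $\frac12\log(1+\rho(r+s))\leq\frac{(r+s)u}2+g_\rho(u)$, with equality when $r=1/u-1/c$. This gives the inequality $\geq$ in~\eqref{e.dual}. For the converse, note that $2\partial_s\Xi=M(s)\leq c$. So the supremum is attained at some $s$ with $c\geq u$, and $r=1/u-1/c$ is nonnegative. Either $M(s)=u$, which means $R(c)=r$, or $s=0$ and $R(\rho)\geq r$. In both cases $c$ maximizes $\sH(r,\cdot,b)$, and equality follows.

Assume now the Lipschitz condition. By Lemma~\ref{l.R}\,\eqref{i.R0}, $R(0)<\infty$ at every step. At a critical point of $\phi$, each pair $(r,c)$ satisfies $R(c)=r$, so each $c$ is a maximizer. Hence every critical value is at least $f(\beta)$. It remains to find a critical point with value $f(\beta)$. We prove by induction that, for every $\beta$, there is such a point $\theta$ which also satisfies
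\begin{align}\label{e.super}
f(\beta')\leq f(\beta)+\nabla_\beta\phi(\beta;\theta)\cdot(\beta'-\beta),\qquad\forall\beta'.
\end{align}
For the root alone, this is the concavity of $\Psi_0$.

Consider a new step. The function minimized in~\eqref{e.rec} is nondecreasing on $[R(0),\infty)$. By~\eqref{e.restrict}, it has a minimizer $r_*\in[R(\rho),R(0)]$. Take the point $\theta$ given by the induction hypothesis at $\beta+r_*e_p$. Let $q=\nabla_\beta\phi(\beta+r_*e_p;\theta)$, and write $q_p=\alpha u/2$. We have $u\in[0,\rho]$, since $2\Psi_0'$, $2\partial_b\Psi_l$ and $2\partial_b\Lambda_l$ lie between $0$ and $\rho_0$, $\rho_l$ and $\alpha_l\tau_l/\alpha_{l^-}$ respectively.

By~\eqref{e.super} at $\beta+r_*e_p$, the point $r_*$ also minimizes $ru/2+K(r,b)$ over $r\geq0$. It does so over $r>-1/\rho$ as well, since $\partial_rK<-\rho/2$ for $r<0$. By~\eqref{e.dK}, $u=c/(1+r_*c)$ for some maximizer $c$ of $\sH(r_*,\cdot,b)$. As $r_*$ lies in the range of $R$, we have $R(c)=r_*$. In view of~\eqref{e.rec_phi}, these two relations say that $(\theta,r_*,c)$ is critical for $\phi^+$. Its value is $f^+(\beta,b)$.

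Using~\eqref{e.super} in~\eqref{e.rec}, we get
\begin{align*}
f^+(\beta',b')\leq f^+(\beta,b)+q\cdot(\beta'-\beta)+\alpha\big(\Gamma(u,b')-\Gamma(u,b)\big).
\end{align*}
So~\eqref{e.super} holds for $f^+$ provided that $\Gamma(u,b')-\Gamma(u,b)\leq\partial_b\Psi(c,b)(b'-b)$. If $u>0$, this follows from~\eqref{e.dual} and the joint concavity of $\Xi$, because $2\partial_s\Xi(s,b)=u$ at $s=1/c-1/\rho$. If $u=0$, then $c=0$ and $\Gamma(0,\cdot)=\inf_rK(r,\cdot)=\Psi(0,\cdot)$ is concave. This completes the proofs of Theorems~\ref{t} and~\ref{t.tree}.\qed

\subsection{Legendre form and mean square errors}

Let $\Xi_l(s,b)=\Psi_l(\frac{\tau_l}{1+\tau_ls},b)+\frac12\log(1+\tau_ls)$, and let
\begin{align*}
J_l(x)=\frac12\sup_{\gamma>0}\left\{\int\log(\gamma+x\lambda)\,\dd\mu_l(\lambda)-\gamma+1\right\},\qquad x\geq0.
\end{align*}
The function $J_l$ is concave and nondecreasing, with $0\leq J_l(x)\leq\frac x2\int\lambda\,\dd\mu_l$. For $x<\int\lambda^{-1}\dd\mu_l$, the number $2J_l'(x)$ is the $R$-transform of $\mu_l$ at $-x$. Define
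\begin{gather*}
\Psi_0^*(u)=\sup_{b\geq0}\left\{\Psi_0(b)-\frac{bu}2\right\},\qquad J_l^*(y)=\sup_{x\geq0}\left\{J_l(x)-\frac{xy}2\right\},\\
\Xi_l^*(v,u)=\sup_{s,b\geq0}\left\{\Xi_l(s,b)-\frac{sv+bu}2\right\}.
\end{gather*}
The next formula is the one postulated in~\cite{Ree}.

\begin{proposition}\label{p.legendre}
The limit in~\eqref{e.tree} is the infimum, over $u_l\in(0,\rho_l]$ and $v_l\in(0,\tau_l]$, of
\begin{align}\label{e.legendre}
\Psi_0^*(u_0)+\sum_{l\neq0}\left[\alpha_{l^-}J_l^*\left(\frac{\alpha_lv_l}{\alpha_{l^-}u_{l^-}}\right)+\alpha_l\big(\Xi_l^*(v_l,u_l)-g_{\tau_l}(v_l)\big)\right]+\sum_{l\in\cT}\frac{\alpha_l\beta_lu_l}2.
\end{align}
\end{proposition}

\begin{proof}
For the root alone, this is concave duality. Suppose that $f(\beta)$ is an infimum in which $\beta_p$ appears only through a term $\alpha\beta_pu/2$, where $u\in(0,\rho]$ is the variable of the vertex $p$. Exchanging two infima in~\eqref{e.rec} shows that the new step adds the term $\alpha\Gamma(u,b)$.

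When the new vector is $X^\pr{l}$, we have $u=v_l$. By~\eqref{e.dual}, $\Gamma(v_l,\cdot)$ is concave with slopes in $[0,\rho_l/2]$. By duality,
\begin{align*}
\Gamma(v_l,b)=\inf_{u_l\in(0,\rho_l]}\left\{\Xi_l^*(v_l,u_l)-g_{\tau_l}(v_l)+\frac{bu_l}2\right\}.
\end{align*}

When the new vector is $\hat X^\pr{l}$, we have $u=u_{l^-}$. Since $\Lambda_l$ does not depend on $\rho$, Lemma~\ref{l.R}\,\eqref{i.R} holds for all $c>0$. So $\tilde K(r,b)=\sup_{c>0}\sH(r,c,b)$ is at least $K(r,b)$, with equality for $r\geq R(\rho)$. By~\eqref{e.restrict}, we may use $\tilde K$ in~\eqref{e.rec}. The substitution $\gamma=u/c$ gives $\tilde K(r,b)=\sup_{u>0}\{J_l(ub)-ru/2\}$. By duality, the added term is then
\begin{align*}
\alpha_{l^-}J_l(u_{l^-}b)=\inf_{v_l\in(0,\tau_l]}\left\{\alpha_{l^-}J_l^*\left(\frac{\alpha_lv_l}{\alpha_{l^-}u_{l^-}}\right)+\frac{\alpha_lbv_l}2\right\}.
\end{align*}
The range of $v_l$ is large enough because $2J_l'\leq\int\lambda\,\dd\mu_l$. This completes the induction.
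\end{proof}

Stopping after the first step gives the formula predicted for the linear model in~\cite{TUK,TCVS}:
\begin{align*}
\lim_{n\to\infty}\frac1nI\left(X;\sqrt\beta W^\pr{1}X+G\,\Big|\,W^\pr{1}\right)=\inf_{u\in(0,\rho_0]}\ \sup_{r\geq0}\left\{\Psi_0(r)-\frac{ru}2+J_1(\beta u)\right\}.
\end{align*}

\begin{corollary}\label{c.mmse}
In the setting of Theorem~\ref{t.tree}, let
\begin{align*}
\mathrm{mmse}_{l,n}(\beta)=\frac1{n_l}\E\left|X^\pr{l}-\E\left[X^\pr{l}\,\big|\,(Y^\pr{k})_{k\in\cT},W\right]\right|^2.
\end{align*}
Suppose that $u_l\to u_l^*$ along every minimizing sequence of~\eqref{e.legendre}. Then
\begin{align*}
\lim_{\eps\downarrow0}\limsup_{n\to\infty}\left|\mathrm{mmse}_{l,n}(\beta+\eps e_l)-u_l^*\right|=0.
\end{align*}
If $\beta_l>0$, then also $\mathrm{mmse}_{l,n}(\beta)\to u_l^*$.
\end{corollary}

\begin{proof}
Let $f$ be the limit in~\eqref{e.tree}. By~\eqref{e.legendre}, $f(\beta+he_l)\leq f(\beta)+\alpha_lhu_l^*/2$ for $h\geq-\beta_l$. Points that minimize~\eqref{e.legendre} at $\beta+he_l$ up to $h^2$ form a minimizing family at $\beta$ as $h\to0$. This gives the reverse inequality up to $o(|h|)$. So $\partial_{\beta_l}f(\beta)=\alpha_lu_l^*/2$, as a right derivative if $\beta_l=0$. At finite $n$, the normalized mutual information is concave in $\beta_l$, with derivative $\frac{n_l}{2n}\mathrm{mmse}_{l,n}$. Both claims follow from the convergence of derivatives of concave functions.
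\end{proof}

When $\beta_l=0$, the vanishing side information cannot be dropped in general. For instance, if $X_1$ is symmetric and $\varphi_1$ is even in its first argument, then $\E[X\,|\,Y^\circ,W]=0$ at every noise level.

\subsection{Proof of Corollary~\ref{c.channel}}

Fix $\eps>0$ and a leaf $l$. Let $z\sim\mathcal N(0,\tau_l)$ and $y\sim Q_l(\cdot\,|z)$. By~\eqref{e.KL}, $I(z;y)<\infty$. Mutual information is a supremum over finite quantizations~\cite{Gray}. Hence there are a measurable map $\mathsf q$ into a finite set of positive integers and a large $\beta_l$ such that $y'=\sqrt{\beta_l}\,\mathsf q(y)+G_1$ satisfies
\begin{align*}
I(z;y\,|\,y')=I(z;y)-I(z;y')\leq\eps.
\end{align*}
We can write $\mathsf q(y)=\varphi_l(z,A^\pr{l}_1)$ with $\varphi_l$ bounded and measurable. Degrade all the observations $Y$ to $Y'$ in this way. Theorem~\ref{t.tree} applies to $Y'$.

By Lemma~\ref{l.tame}, $Z^\pr{l}_1\to z$ in total variation, with uniformly integrable squares. To obtain $\frac1nI(Z;Y'|W)$ from the left-hand side of~\eqref{e.tree}, we subtract, for each leaf, the term $\frac{n_l}nI(X^\pr{l}_1;Y'^{\pr{l}}_1|Z^\pr{l}_1)$. This term tends to $\alpha_l\Psi_l(0,\beta_l)$. Moreover, $\Psi_l(c,\beta_l)-\Psi_l(0,\beta_l)=I(z;y'|V)$ when $z=\sqrt{\tau_l-c}\,V+\sqrt cN$. So the corollary holds for $Y'$.

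It remains to bound the effect of the degradation. On the scalar side, for every $c$,
\begin{align*}
0\leq I(z;y|V)-I(z;y'|V)=I(z;y\,|\,y',V)\leq I(z;y\,|\,y')\leq\eps.
\end{align*}
Given $(Z^\pr{l}_j,Y'^{\pr{l}}_j)$, the output $Y^\pr{l}_j$ is independent of $W$ and of the other inputs and outputs. So the chain rule gives
\begin{align*}
0\leq I(Z;Y|W)-I(Z;Y'|W)\leq\sum_{l\text{ leaf}}n_l\left(I(Z^\pr{l}_1;Y^\pr{l}_1)-I(Z^\pr{l}_1;Y'^{\pr{l}}_1)\right).
\end{align*}
Now $I(Z^\pr{l}_1;Y^\pr{l}_1)=\E\,\mathrm{KL}(Q_l(\cdot\,|Z^\pr{l}_1)\|\nu_l)-\mathrm{KL}(P_{Y^\pr{l}_1}\|\nu_l)$. The first term converges, by~\eqref{e.KL} and uniform integrability. Relative entropy and mutual information are lower semicontinuous, so the upper limit of each bracket above is at most $I(z;y)-I(z;y')\leq\eps$. We conclude by letting $\eps\to0$.\qed

\section{Auxiliary results}\label{s.aux}

We prove here the facts about $\imath_n$ and tame sequences that were used above. None of them relies on the results of the previous sections.

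\subsection{Stability of the free energy}

The first lemma holds for an arbitrary disorder.

\begin{lemma}\label{l.stab}
Let $T,T'$ be square integrable vectors in $\R^d$, with the same disorder and the same noise $G$. Then
\begin{align*}
\E|\imath_n(T)-\imath_n(T')|\leq\frac{2\sqrt d}n\left(\E|T-T'|^2\right)^{1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Delta=T'-T$ and $T_s=T+s\Delta$ for $s\in[0,1]$. Let $(x,\delta)$ be a sample from the conditional law $\la\cdot\ra$ of $(T_s,\Delta)$ given $(\omega,T_s+G)$. Differentiating~\eqref{e.density}, we get
\begin{align*}
n\,\partial_s\imath_n(T_s)=\la(T_s+G-x)\cdot(\Delta-\delta)\ra.
\end{align*}
By the Nishimori identity, $T_s+G-x$ has the law of $G$ under $\E\la\cdot\ra$, and $\delta$ has the law of $\Delta$. Apply the Cauchy--Schwarz inequality and integrate in $s$.
\end{proof}

\subsection{Concentration of the norm and the free energy}

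\begin{lemma}\label{l.concent}
If $T$ is tame, then $\frac1n\var|T|\to0$ and $\E|\imath_n(T)-\cI_n(T)|\to0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.stab}, we may assume that $T=h_n(\Theta)$ is regular. The Poincar\'e inequality $\var g\leq C\E|\nabla g|^2$ holds with $C=1$ for a standard Gaussian vector, and with $C=O(1/m)$ for the Haar measure on $SO(m)$ with the Hilbert--Schmidt metric~\cite[Chapter~5]{Meckes}. By tensorization, it holds for $(\Theta,G)$ with a constant independent of $n$. This gives $\var|T|=O(1)$.

In~\eqref{e.density}, we can write $x=h_n(\xi',\eta,(\sqrt nO'_j)_j)$ and integrate over an independent Gaussian vector $\xi'$. For each $\xi'$, the exponent is a function of $(\Theta,G)$ with local Lipschitz constant at most $C(\sqrt n+|G|)$. The same bound then holds for $n\,\imath_n(T)$. Hence $\var\imath_n(T)=O(1/n)$.
\end{proof}

\subsection{Propagation of tameness}

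In both lemmas below, $X\in\R^m$ is tame, $m/n$ has a positive limit, $\frac1m\E|X|^2\to\rho>0$, and $Z=OX$ for a fresh Haar matrix $O$.

\begin{lemma}\label{l.tame}
The vector $Z$ is tame, $Z_1\to\mathcal N(0,\rho)$ in total variation, and $Z_1^2$ is uniformly integrable. Let $X'=\psi(Z,A,B)$ with $A,B$ fresh, and suppose that
\begin{align}\label{e.moment}
\frac1m\E|X'|^2\to\|\psi\|_\rho^2<\infty.
\end{align}
Then $X'$ is tame, and $\frac1m\E|X'-\tilde\psi(Z,A,B)|^2\to\|\psi-\tilde\psi\|_\rho^2$ for every bounded measurable $\tilde\psi$. Condition~\eqref{e.moment} holds whenever $\E\psi(x,A_1,B_1)^2\leq C(1+x^2)$ for all $x$.
\end{lemma}

\begin{proof}
Let $\tilde X$ be a regular approximation of $X$. Since $|\tilde X|\leq C\sqrt n$, the vector $O'\tilde X$ is a Lipschitz function of $\Theta$, and hence it is regular. Moreover, $|Z-O'\tilde X|\leq2|Z_1|+|X-\tilde X|$ and $\E Z_1^2=\frac1m\E|X|^2=O(1)$. So $Z$ is tame.

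By Lemma~\ref{l.concent}, $|X|/\sqrt m\to\sqrt\rho$ in $L^2$. Given $|X|>0$, the density of $Z_1$ is proportional to $(1-x^2/|X|^2)_+^{(m-3)/2}$. Scheff\'e's lemma gives the convergence in total variation. It follows that every measurable function of $(Z_1,A_1,B_1)$ converges in law.

For nonnegative variables that converge in law to an integrable limit, convergence of the means to the limiting mean is equivalent to uniform integrability for large $n$. This applies to $Z_1^2$, and then gives the last claim. Under~\eqref{e.moment}, it applies to $\psi(Z_1,A_1,B_1)^2$. So $(\psi-\tilde\psi)(Z_1,A_1,B_1)^2$ is also uniformly integrable, which gives the stated limit by exchangeability of the coordinates.

Finally, a bounded Lipschitz $\tilde\psi$ maps regular approximations of $Z$ to regular approximations of $\tilde\psi(Z,A,B)$. Such functions are dense for $\|\cdot\|_\rho$, so $X'$ is tame.
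\end{proof}

\begin{lemma}\label{l.linear}
Let $\Sigma$ be a fresh, known, rectangular diagonal matrix with $m$ columns, $O(n)$ rows and nonincreasing nonnegative entries. Suppose that $\Sigma^\intercal\Sigma$ satisfies the spectral conditions in~\ref{H2} with limit $\mu$. Then $\Sigma Z$ is tame and $\frac1m\E|\Sigma Z|^2\to\rho\int\lambda\,\dd\mu$. If $\lambda_1,\dots,\lambda_m$ are fresh, known and i.i.d.\ with law $\mu$, and $T$ is tame and does not depend on the fresh variables, then
\begin{align*}
\cI_n\left(T,\sqrt b\,\Sigma Z\right)-\cI_n\left(T,\big(\sqrt{b\lambda_i}Z_i\big)_{i\leq m}\right)\to0,\qquad\forall b\geq0.
\end{align*}
\end{lemma}

\begin{proof}
Let $s_1\geq\dots\geq s_m$ be the square roots of the eigenvalues of $\Sigma^\intercal\Sigma$. Let $q:(0,1]\to\R_+$ be nonincreasing and such that $q^2$ has law $\mu$ under the Lebesgue measure. By assumption, $x\mapsto s_{\lceil mx\rceil}$ converges to $q$ in measure on the product of $(0,1]$ with the probability space, and the $L^2$ norms converge. Therefore
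\begin{align}\label{e.quantile}
\E\int_0^1\left(s_{\lceil mx\rceil}-q(x)\right)^2\dd x\to0.
\end{align}
If $\Sigma'$ is diagonal with entries $s_i'$, and $(\Sigma,\Sigma')$ is independent of $Z$, then
\begin{align}\label{e.diag}
\E|(\Sigma-\Sigma')Z|^2=\frac{\E|X|^2}m\,\E\sum_i(s_i-s_i')^2.
\end{align}
The choice $\Sigma'=0$ gives the limit of the norm. The choice $s_i'=\min\{q(i/m),C\}$ gives a deterministic matrix of bounded norm, so $\Sigma'Z$ is tame. Letting $C\to\infty$ and using~\eqref{e.quantile}, we see that $\Sigma Z$ is tame.

For the last claim, we may treat $\Sigma$ as an $m\times m$ matrix, since coordinates that vanish identically carry no information. We may also sort the $\lambda_i$ in nonincreasing order, since the rows of $O$ are exchangeable. The sorted values $\sqrt{\lambda_i}$ satisfy~\eqref{e.quantile} too. The claim now follows from~\eqref{e.diag} and Lemma~\ref{l.stab}.
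\end{proof}

\end{document}
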